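\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=1.2in]{geometry}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\im}{Im}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Gaps for potentials with a jump]{Avoided crossings and the ten martini problem for quasiperiodic Schr\"odinger operators with a jump}
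\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $C^1$ sampling function with one jump gives Cantor spectrum at every irrational frequency, and that this fails for Lipschitz functions. The main step is to show that near almost every energy the eigenvalue branches are monotone on the scale $1/q$, whatever the shape of the potential.
\end{abstract}

\maketitle

\section{Introduction}

The ten martini problem asked for a proof that the almost Mathieu operator has Cantor spectrum at all irrational frequencies. Since its solution \cite{aj}, the name has passed to the same question for other sampling functions. We answer it here for smooth functions with one jump.

Let $f:[0,1]\to\RM$ be continuous, and define operators on $\ell^2(\ZM)$ by
\begin{equation}\label{sch}
(H(x)\psi)_n=\psi_{n-1}+\psi_{n+1}+f(\{x+n\alpha\})\psi_n .
\end{equation}
For irrational $\alpha$ the spectrum $\Sigma$ is independent of $x$. We write $L(E)$ for the Lyapunov exponent. Our main result is the following.

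\begin{theorem}\label{th:main}
Let $f\in C^1([0,1])$ and $f(0)\neq f(1)$. Then $\Sigma$ is a Cantor set for every irrational $\alpha$.
\end{theorem}

Nothing is assumed about the size of $f$, its critical points or its flat pieces. The theorem covers an open dense subset of $C^1([0,1])$, which contains for instance $f(t)=2\lambda\cos2\pi t+\varepsilon t$ for all $\lambda$ and all $\varepsilon\ne0$.

Damanik and Killip \cite{dk} showed that a jump destroys the absolutely continuous spectrum. Theorem~\ref{th:main} says that it also destroys all intervals in the spectrum. In contrast with their result, this depends on the regularity of $f$ away from the jump, and $C^1$ cannot be weakened to Lipschitz.

\begin{theorem}\label{th:lip}
Let $f_0$ be Lipschitz on $[0,1]$, let $J\subset(\min f_0+2,\max f_0-2)$ be a compact interval, and let $\varepsilon>0$. There are an irrational $\alpha$ and a function $f$ with
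\[
f(0)=f_0(0),\quad f(1)=f_0(1),\quad \|f-f_0\|_\infty<\varepsilon,\quad \Lip f<\Lip f_0+\varepsilon,
\]
such that $J\subset\Sigma$ and $L>0$ almost everywhere on $J$.
\end{theorem}

Earlier results for discontinuous $f$ concern two special shapes. For many step functions the spectrum has measure zero \cite{dl}. For monotone $f$, Kachkovskiy, Parnovski and Shterenberg \cite{kps} deduced Cantor spectrum at Diophantine frequencies from the localization theorem of \cite{jk}, by treating the jump as a rank-one perturbation. Jitomirskaya and Stoiber \cite{js} then reached all irrational frequencies, and in particular proved Theorem~\ref{th:main} when $f'>0$. They also announce an extension to the class of \cite{jls}, for which the finite-volume eigenvalues are still increasing in $x$. For general $f$ the eigenvalues move in both directions. A jump which opens a gap in an increasing branch then makes a decreasing branch overlap itself, and a gap in one branch may be covered by another.

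Branches of both directions are familiar from continuous sampling functions, where gaps come from resonances between them. This mechanism is due to Sinai \cite{sinai}. It gives Cantor spectrum for $C^2$ functions of cosine type at large coupling and Diophantine frequencies \cite{wz,fv}. Goldstein and Schlag \cite{gs} used it for analytic functions in the region $L>0$ and almost every frequency, and Han, Schlag and Yang \cite{hsy} for every Diophantine frequency. Using duality, Ge, Jitomirskaya and You \cite{gjy} proved that for analytic functions and all irrational $\alpha$ the spectrum contains no interval in $\{L>0\}$. These arguments need either analyticity on the whole circle or a perturbative regime, and neither is available in Theorem~\ref{th:main}.

Intervals in the spectrum were constructed for merely continuous functions by Avila, Damanik and Zhang \cite{adz}. Analytic examples with $L=0$ have been announced by Argentieri and Avila, as reported in \cite{gjy}. Theorem~\ref{th:lip} with $f_0(0)=f_0(1)$ shows that the theorem of \cite{gjy} does not extend to Lipschitz functions on the circle.

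Our starting point is the discovery in \cite{js} that monotonicity and interlacing control the spectrum on the scale $1/q$, where $q$ is a continued fraction denominator, and that control on this scale suffices at every frequency. We show that the monotonicity need not be assumed. Near almost every energy, and on that scale, $H$ splits into finitely many strictly monotone pieces. We now define the function which counts them.

Call a bounded measurable family $Y(x)$ of operators \emph{covariant} if $Y(x+\alpha)$ is the translate of $Y(x)$ by one site, as it is for $H$. Put
\[
\tau(Y)=\int_0^1\langle\delta_0,Y(x)\delta_0\rangle\,dx,\qquad \|Y\|_s=\tau(|Y|^s)^{1/s},\qquad P_I=\mathbf 1_I(H).
\]
Then $\tau$ is a trace. Let $\dot H(x)$ be multiplication by $f'(\{x+n\alpha\})$. By the mean ergodic theorem, the averages
\begin{equation}\label{eq:average}
\dot H_T=\frac1T\int_0^Te^{itH}\dot He^{-itH}\,dt
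\end{equation}
converge in $\|\cdot\|_2$ to a bounded self-adjoint family $Q$ which commutes with $H$. This is the usual construction of an asymptotic velocity (see \cite{asch}), applied to the derivative in the phase.

\begin{definition}
The \emph{branch count} $\kappa(E)$ is the density of the absolutely continuous part of the finite measure $I\mapsto\tau(|Q|P_I)$.
\end{definition}

In the next two theorems $f$ is as in Theorem~\ref{th:main} and $\alpha$ is irrational.

\begin{theorem}\label{th:one}
For almost every $E\in\Sigma$ one has $\kappa(E)\geq1$.
\end{theorem}

\begin{theorem}\label{th:step}
Let $J\subset\Sigma$ be an open interval. If $\kappa\geq k$ almost everywhere on $J$, then $\kappa\geq k+1$ almost everywhere on $J$.
\end{theorem}

The main result follows at once.

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $\Sigma$ contained an interval, these theorems would give $\kappa=\infty$ almost everywhere on it. This is impossible because $\kappa$ is integrable. The set $\Sigma$ is compact and has no isolated points \cite{df}, so it is a Cantor set.
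\end{proof}

\begin{remark}
\begin{enumerate}
\item Since $\int\kappa\le\|Q\|_1\le\|\dot H\|_1$, Theorem~\ref{th:one} also gives $|\Sigma|\le\int_0^1|f'|$.
\item The proof of Theorem~\ref{th:step} uses that there is only one jump. We make no claim for several jumps.
\item The frequencies in Theorem~\ref{th:lip} are Liouville. We do not know whether Diophantine examples exist.
\end{enumerate}
\end{remark}

\subsection{Main ideas}
We magnify energy and phase by $q$ around a typical energy and look at boxes of length comparable to $q$. At such an energy $\dot H$ may be replaced by $Q$. Since $Q$ commutes with $H$, the magnified eigenvalue curves converge to straight lines. A horizontal line would concentrate the density of states too much, so all slopes are nonzero. This replaces the monotonicity assumed in \cite{js} and is proved in Section~\ref{sec:lines}.

In Section~\ref{sec:boxes} we use the endpoint estimate of \cite{js}. Eigenvalue spacing of order $1/q$, the Thouless formula and the corner entry of the resolvent together make eigenfunctions exponentially small at the ends of a box. This reduces the computation of $\kappa$ to finitely many boxes, with an error $e^{-cq}$.

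We then choose the energy so that an increasing and a decreasing line cross, with eigenfunctions at distance $o(q)$ from each other. The true eigenvalues avoid each other by at least $e^{-o(q)}$, which is much larger than the error. Such an avoided crossing removes two branches, while interlacing allows the jump to restore only one. Several crossings may occur at once, and they may occur at the jump itself. Section~\ref{sec:cross} handles all these cases by a total variation inequality. Section~\ref{sec:gaps} finds the crossing. That both directions are present follows from the cyclicity of $\delta_1$ for the half-line operator, which is also the source of the gaps in \cite{js}.

Theorem~\ref{th:lip}, proved in Section~\ref{sec:lip}, uses the threshold $1/q$ from the other side. Gaps of a periodic approximant whose total length is $o(1/q)$ can be closed with almost no change in the Lipschitz constant.

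\section{Monotone branches at almost every energy}\label{sec:lines}

In Sections~\ref{sec:lines}--\ref{sec:gaps} we assume the conditions of Theorem~\ref{th:main}. Replacing $f$ by $-f$ if necessary, we take $d=f(1)-f(0)>0$. The left limit of $H$ at $0$ is
\[
H(0-)=H(0)+d\,|\delta_0\rangle\langle\delta_0| .
\]
Let $G(x,z)=(H(x)-z)^{-1}$, and let $\nu(I)=\tau(P_I)$ be the density of states measure. By \cite{dk}, $L>0$ almost everywhere, and $H(x)$ has no absolutely continuous spectrum for almost every $x$. The absolutely continuous spectrum is constant on a minimal hull \cite{ls}, so $H(0)$ has none either.

The letter $q$ denotes a continued fraction denominator of $\alpha$, and $q^+$ is the next one. We have
\begin{equation}\label{eq:cf}
\dist(m\alpha,\ZM)>\frac1{2q}\qquad\text{for }0<|m|<q .
\end{equation}
Also, any $q$ consecutive points of an orbit are $2/q$-dense. Hence a translation of $\ZM$ moves any given site into $[-q,q]$ and, at the same time, any given phase into $[-2/q,2/q]$. We call this \emph{recentering}.

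\begin{lemma}\label{lem:Q}
For every interval $I$ one has $\int_I\kappa\le\|P_I\dot HP_I\|_1$. For almost every $E$,
\begin{equation}\label{eq:offdiag}
\|P_I(\dot H-Q)P_I\|_2^2=o(h),\qquad I=[E-h,E+h],\quad h\to0 .
\end{equation}
\end{lemma}

\begin{proof}
The operator $QP_I$ is a limit of averages of unitary conjugates of $P_I\dot HP_I$, which gives the first claim.

By \eqref{eq:average}, $\|P_I(\dot H-\dot H_T)P_I\|\le CTh$. Moreover $\|P_I(\dot H_T-Q)P_I\|_2^2\le\mu_T(I)$, where $\mu_T(I)=\tau(P_I(\dot H_T-Q)^2)$. So the left side of \eqref{eq:offdiag}, divided by $2h$, has upper limit at most the density $\mu_T'(E)$, for almost every $E$ and all integers $T\geq1$. The total mass of $\mu_T$ tends to zero, hence $\inf_T\mu_T'(E)=0$ almost everywhere.
\end{proof}

Fix a number $k'$ and a set of positive measure on which $\kappa\le k'$. Almost every $E$ has the following properties. The distribution functions of $\nu$ and of $\tau(|Q|P_I)$ are differentiable at $E$. The estimate \eqref{eq:offdiag} holds and $L(E)>0$. The function $\im G_{00}(\cdot,E+ih)$ tends to zero in measure. Finally, $G_{00}(0,E+ih)$ has a real limit different from $-1/d$.

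By Egorov's theorem, our set has a compact subset $\cE$ of positive measure on which all these limits are uniform. We also arrange that on $\cE$ the density of $\nu$ is bounded, $L\geq L_0>0$, and $|1+dG_{00}(0,E+i0)|$ is bounded below.

A \emph{regular sequence} is a sequence of denominators $q\to\infty$ together with energies $E_q$ such that $\dist(E_q,\cE)\le\omega_q/q$. Here $\omega_q\to\infty$ is fixed once and for all. Moving the energy by $\omega/q$ multiplies the errors on the scale $1/q$ by a factor depending only on $\omega$. So if $\omega_q$ grows slowly enough, then $\omega_q=o(q)$ and every regular sequence satisfies the following, with $z_q=E_q+i/q$.
\begin{itemize}
\item[(R1)] $\nu(I)\le C|I|+o(1/q)$, uniformly over intervals $I$ within distance $\omega_q/q$ of $E_q$.
\item[(R2)] For each fixed $b>0$ and $I=[E_q-b/q,E_q+b/q]$,
\[
\|P_I(\dot H-Q)P_I\|_2^2=o(1/q),\qquad \|QP_I\|_1\le(k'+o(1))|I| .
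\]
\item[(R3)] $\im G_{00}(\cdot,z_q)\to0$ in measure.
\item[(R4)] $\im G_{00}(0,z_q)\to0$, and $|1+dG_{00}(0,z_q)|$ is bounded below.
\end{itemize}
We fix a regular sequence, pass to subsequences freely, and put
\[
K(x)=q\,(H(x)-E_q).
\]

\subsection{Negligible perturbations}
For two sequences of self-adjoint operators we write $K\sim K'$ if
\begin{equation}\label{eq:resdist}
\|(K-i)^{-1}-(K'-i)^{-1}\|
\end{equation}
tends to zero. Then $g(K)-g(K')\to0$ in norm for every $g\in C_0(\RM)$. With $\|u\|_K=\|(K-i)u\|$, the number \eqref{eq:resdist} is the least $\epsilon$ such that
\begin{equation}\label{eq:form}
|\langle u,(K'-K)v\rangle|\le\epsilon\,\|u\|_K\|v\|_{K'}\qquad\text{for all }u,v .
\end{equation}
In particular, $\sim$ is preserved when the same uniformly bounded operator is added to both sides. For $K=K(x)$ and $K'=K+qt|w\rangle\langle w|$ with $w$ real, the number \eqref{eq:resdist} equals
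\begin{equation}\label{eq:rankone}
\frac{|t|\,\im\langle w,G(x,z_q)w\rangle}{|1+t\langle w,G(x,z_q)w\rangle|}.
\end{equation}

The relation $\sim$ is local on the scale $q$. In the next lemma, $K$ and $K_j$ are $q$ times Schr\"odinger operators on $\ZM$.

\begin{lemma}\label{lem:local}
Fix $\theta>0$. Let $c_j$ be sites at mutual distances at least $\theta q$, and let $W_j$ be symmetric matrices supported on $\{c_j,c_j+1\}$. Suppose that, uniformly in $j$, we have $K_j+W_j\sim K_j$ and $K_j-K=O(1)$ on the sites within $\theta q/2$ of $c_j$. Then $K+\sum_jW_j\sim K$.
\end{lemma}

\begin{proof}
Put $K'=K+\sum W_j$. Take cutoffs $\chi_j$ which equal $1$ near $c_j$, are supported within $\theta q/3$ of it, and have Lipschitz constant $O(1/q)$. Their commutators with $K$ are uniformly bounded and have disjoint supports. Hence
\[
\sum_j\|\chi_ju\|_{K_j}^2\le C\|u\|_K^2,\qquad \sum_j\|\chi_jv\|^2_{K_j+W_j}\le C\|v\|_{K'}^2 .
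\]
Now apply \eqref{eq:form} to each term of $\langle u,(K'-K)v\rangle=\sum_j\langle\chi_ju,W_j\chi_jv\rangle$ and use the Cauchy--Schwarz inequality.
\end{proof}

The first consequence is that the jump is invisible on the scale $1/q$.

\begin{lemma}\label{lem:linear}
Uniformly in $x$ and in bounded $y$,
\[
K(x+y/q)\sim K(x)+y\dot H(x),\qquad \bigl\|(\dot H(x+y/q)-\dot H(x))(K(x)-i)^{-1}\bigr\|\to0 .
\]
\end{lemma}

\begin{proof}
By (R4) and \eqref{eq:rankone}, $K(0-)\sim K(0)$. Also $\|(K(0)-i)^{-1}\delta_0\|^2=q^{-1}\im G_{00}(0,z_q)\to0$. Thus $|u(0)|\le o(1)\|u\|_K$ for both $K=K(0)$ and $K=K(0-)$.

Let $|y|\le1/4$, and let $D$ be the set of sites whose phase crosses the discontinuity between $x$ and $x+y/q$. By \eqref{eq:cf} these sites are at least $q$ apart. Within distance $q/2$ of each of them, $K(x)$ differs by $O(1)$ from a translate of $K(0-)$ if $y>0$, or of $K(0)$ if $y<0$. Lemma~\ref{lem:local} gives $K(x)-\sgn(y)\,qd\,\mathbf 1_D\sim K(x)$, and its cutoffs give $\|\mathbf 1_D(K(x)-i)^{-1}\|\to0$. Since $f\in C^1([0,1])$,
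\begin{align*}
K(x+y/q)&=K(x)-\sgn(y)\,qd\,\mathbf 1_D+y\dot H(x)+O(1)\mathbf 1_D+o(1),\\
\dot H(x+y/q)&=\dot H(x)+O(1)\mathbf 1_D+o(1).
\end{align*}
Both claims follow. Larger $y$ are reached in finitely many steps.
\end{proof}

The second consequence is that we can pass to boxes without creating boundary states. A \emph{cut} at the site $c$ is the perturbation $-|w\rangle\langle w|$ of $H$, where
\[
w=\lambda\delta_c+\lambda^{-1}\delta_{c+1},\qquad\lambda\in\{1,2,3\}.
\]
It removes the hopping between $c$ and $c+1$ and changes two diagonal entries by bounded amounts. We call it \emph{negligible at $x$} if $K(x)-q|w\rangle\langle w|\sim K(x)$.

\begin{lemma}\label{lem:cuts}
Fix $0<\theta<1$. For every $x$, every interval of length $\theta q$ contains a cut which is negligible at $x$, uniformly in $x$ and in the interval.
\end{lemma}

\begin{proof}
At most one site of the interval crosses the discontinuity as the phase runs through $X=[x,x+1/(4q)]$. Take a subinterval of length $\theta q/8$ at distance at least $\theta q/8$ from this site and from the ends. For $c$ in the subinterval, the arcs $X+c\alpha$ are disjoint and their total length is bounded below. By (R3) there are such a $c$ and a phase $x'\in X$ for which the entries $G_{cc}$ and $G_{c+1,c+1}$ of $G=G(x',z_q)$ have imaginary parts $o(1)$. Then $\im\langle w,Gw\rangle=o(1)$ for each $\lambda$.

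Put $g=2G_{c,c+1}-1$. Writing $G$ in terms of Weyl solutions gives $g^2-4G_{cc}G_{c+1,c+1}=1$. Therefore the coefficients in
\[
\langle w,Gw\rangle-1=\lambda^2G_{cc}+g+\lambda^{-2}G_{c+1,c+1}
\]
are not all small, and for one of the three values of $\lambda$ this expression is bounded away from zero. By \eqref{eq:rankone} that cut is negligible at $x'$. By Lemma~\ref{lem:local} it is negligible at $x$.
\end{proof}

\subsection{Lines}
Attach to the site $n$ at phase $x$ the point $(t,y)=(n/q,qx)$. Translations of $\ZM$ act on these points through the unimodular lattice
\[
\Lambda_q=\{(-m/q,\ q(m\alpha+l)):m,l\in\ZM\},
\]
and a site is at the discontinuity exactly when its point lies in $\Lambda_q$. By \eqref{eq:cf}, nonzero vectors of $\Lambda_q$ have length at least $1/2$. We may therefore assume that $\Lambda_q$ converges to a lattice $\Lambda$.

Write $K[y]=K(y/q)$. A \emph{box} is a sequence of intervals $Z\subset[-Cq,Cq]$ with $|Z|\geq q/C$, bounded by two cuts which are negligible at $y/q$ locally uniformly in $y$. We denote by $H_Z$ and $K_Z[y]$ the Jacobi matrices on $Z$ obtained after making these cuts. By Lemma~\ref{lem:local}, $K[y]\sim K_Z[y]\oplus K_{\ZM\setminus Z}[y]$. Hence Lemma~\ref{lem:linear} gives
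\begin{equation}\label{eq:boxlinear}
K_Z[y]\sim K_Z[0]+y\dot H(0)|_Z .
\end{equation}

Fix a countable dense set $\mathcal T\subset\RM$ which avoids the first coordinates of $\Lambda$. For $t\in\mathcal T$, Lemma~\ref{lem:cuts} with $\theta\to0$ slowly provides a cut at a site $c(t)=tq+o(q)$ which is negligible at $0$. For bounded $y$, the sites that cross the discontinuity stay at a distance of order $q$ from $c(t)$. So the cut remains negligible at $y/q$, and $Z(t,t')=(c(t),c(t')]$ is a box for all $t<t'$ in $\mathcal T$.

On this scale a single box is controlled by averages over the phase. If $X$ is an arc of length at most $1/(2q)$, then by \eqref{eq:cf} the arcs $X+n\alpha$, $n\in Z$, have bounded overlap. For covariant $Y$ this gives
\begin{equation}\label{eq:HS}
\int_X\|Y(x)\mathbf 1_Z\|_{\mathrm{HS}}^2\,dx\le C\|Y\|_2^2 .
\end{equation}
The next lemma takes the place of the eigenvalue spacing in \cite{js}.

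\begin{lemma}\label{lem:spacing}
For every box, every $y$ and every $h\geq1$, the matrix $K_Z[y]$ has at most $Ch$ eigenvalues in $[-h,h]$.
\end{lemma}

\begin{proof}
Suppose there are $j$ of them. In the span of their eigenvectors, consider the vectors that vanish at the ends of $Z$ and at the boundedly many sites which cross the discontinuity for $y'\in[y,y+1/4]$. They form a space of dimension at least $j-C$, on which $\|K[y']u\|\le(h+C)\|u\|$ for all these $y'$. Let $I$ be centered at $E_q$ with radius $2(h+C)/q$. Then $\|P_I(y'/q)\mathbf 1_Z\|_{\mathrm{HS}}^2\geq\frac34(j-C)$. By \eqref{eq:HS}, $j-C\le C'q\,\nu(I)$, and (R1) finishes the proof.
\end{proof}

\begin{proposition}\label{prop:lines}
For every box there is, along a subsequence, an at most countable family of \emph{lines}
\[
\ell_j(y)=b_j+a_jy,\qquad 0<|a_j|\le\|f'\|_\infty,
\]
with finitely many $b_j$ in each bounded set, such that the following holds. Let $y_q\to y$, and let $U$ be a bounded interval whose endpoints differ from all $\ell_j(y)$. Then the eigenvalues of $K_Z[y_q]$ in $U$ converge, with multiplicity, to the numbers $\ell_j(y)\in U$. The eigenvalues of the compression of $\dot H(y_q/q)$ to their spectral subspace converge to the corresponding slopes $a_j$.
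\end{proposition}

\begin{proof}
Order the normalized eigenvectors $\phi_j$ of $K_Z[0]$ by the modulus of the eigenvalue, and identify them with the basis vectors of $\ell^2(\mathbb N)$. Along a subsequence the eigenvalues tend to limits $b_j$, and $\langle\phi_i,\dot H(0)\phi_j\rangle\to A_{ij}$. Discard the indices with $b_j=\pm\infty$ and put $B=\operatorname{diag}(b_j)$.

By Lemma~\ref{lem:spacing}, the resolvent of $K_Z[0]$ converges in norm to the compact resolvent of $B$, both extended by zero. Weak convergence between two compact factors becomes norm convergence. So the Neumann series at a large imaginary spectral parameter, together with \eqref{eq:boxlinear}, shows that the resolvent of $K_Z[y_q]$ converges in norm to that of $B+yA$. Spectral projections converge in norm as well. By Lemma~\ref{lem:linear}, the compressions of $\dot H(y_q/q)$ converge to those of $A$. It remains to prove that $A$ commutes with $B$ and has trivial kernel.

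Suppose $A_{ij}\neq0$ and $b_i\ne b_j$. Take $g_1,g_2\in C_c(\RM)$ with disjoint supports and $g_1(b_i)=g_2(b_j)=1$. Put $Y=g_1(K)\dot Hg_2(K)$. By Lemma~\ref{lem:linear}, $\|Y(y/q)\mathbf 1_Z\|\geq|A_{ij}|/2$ for $y$ in a fixed neighborhood of $0$ and large $q$. So \eqref{eq:HS} gives $\|Y\|_2^2\geq c/q$. On the other hand $g_1(K)Qg_2(K)=0$, so (R2) gives $\|Y\|_2^2=o(1/q)$. This contradiction shows that $A$ and $B$ can be diagonalized together.

Suppose some $a_j=0$. Let $I$ have center $E_q+b_j/q$ and radius $\epsilon/q$. Then $\|P_I(y/q)\mathbf 1_Z\|\to1$ for $|y|\le1/4$. By \eqref{eq:HS}, $\nu(I)\geq c/q$ for large $q$, with $c$ independent of $\epsilon$. This contradicts (R1).
\end{proof}

Pass to a subsequence which works for all the boxes $Z(t,t')$. For $t<t'<t''$ the lines of $Z(t,t'')$ are those of $Z(t,t')$ together with those of $Z(t',t'')$, since the middle cut is negligible. We thus obtain a single family of lines, each with a \emph{location} $t_j\in\RM$. The lines of $Z(t,t')$ include all those located in $(t,t')$, and only ones located in $[t,t']$.

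A \emph{quasimode at $(y,e)$} is a sequence of unit vectors $u_q$ whose spectral measures for $K[y_q]$, for some $y_q\to y$, converge to the point mass at $e$. Its \emph{slope} is the limit of $\langle u_q,\dot H(y_q/q)u_q\rangle$, which exists along a subsequence.

\begin{lemma}\label{lem:quasi}
If a quasimode at $(y,e)$, possibly defined only along a subsequence, is supported in $[tq-o(q),t'q+o(q)]$, then some line through $(y,e)$ is located in $[t,t']$. The slope of the quasimode lies in the convex hull of the slopes of such lines.

Conversely, at each point of $\ell_j$ there is a quasimode of slope $a_j$ supported within $o(q)$ of $t_jq$. The set of located lines is invariant under $\Lambda$.
\end{lemma}

\begin{proof}
A sequence supported in a box is a quasimode for $K$ if and only if it is one for $K_Z$. For the first claim, apply Proposition~\ref{prop:lines} to a box slightly larger than $[t,t']$, containing no further lines through $(y,e)$. For the converse, apply it to boxes which shrink slowly to $t_j$. Translates of quasimodes are quasimodes, and a line covered by countably many lines is one of them. This gives the invariance.
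\end{proof}

\section{Reduction to finitely many boxes}\label{sec:boxes}

Let $F=\{(t_j,y):\ell_j(y)=0\}$. This set is locally finite and $\Lambda$-periodic. Choose a finite set of representatives $\zeta=(t_\zeta,y_\zeta)$ of $F/\Lambda$, using $(0,0)$ if $\Lambda\subset F$. Fix $\theta>0$ so that distinct points of $F\cup\Lambda$ are more than $10\theta$ apart. Put
\[
Z_\zeta=Z(t_\zeta^-,t_\zeta^+),\qquad \theta/2<\pm(t_\zeta^\pm-t_\zeta)<\theta .
\]
The lines of $Z_\zeta$ through $(y_\zeta,0)$ are all located at $t_\zeta$. Let $r_\zeta$ be their number, and let $r=\sum_\zeta r_\zeta$. Fix $0<\rho<\theta$ so small that all other lines of $Z_\zeta$ avoid the rectangle $|y-y_\zeta|\le\rho$, $|e|\le3\rho\|f'\|_\infty$.

For $|y-y_\zeta|\le\rho$ and large $q$, the matrix $K_{Z_\zeta}[y]$ then has exactly $r_\zeta$ eigenvalues of modulus at most $2\rho\|f'\|_\infty$. We call them the \emph{low eigenvalues} $e_{\zeta,j}(y)$. In this range the matrix is $C^1$ in $y$, except that for $\zeta=(0,0)$ it has one jump, at $y=0$ and at the site $0$. Let
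\[
n(e)=\#\{(\zeta,j,y):\ |y-y_\zeta|\le\rho,\ e_{\zeta,j}(y)=e\}.
\]

\begin{lemma}\label{lem:endpoint}
Uniformly for $|y-y_\zeta|\le\rho$, the normalized low eigenvectors are at most $e^{-cq}$ at both ends of $Z_\zeta$. Distinct low eigenvalues of $K_{Z_\zeta}[y]$ differ by at least some $\sigma_q=e^{-o(q)}$.
\end{lemma}

\begin{proof}
The first part follows the endpoint estimate of \cite{js}. Let $\phi$ be a low eigenvector, and let $E$ be its eigenvalue for $H_{Z_\zeta}$. Take $Z=Z(t,t_\zeta^+)$ with $t_\zeta<t<t_\zeta^+$. The vector $(H_Z-E)\phi|_Z$ is bounded and supported at the left end of $Z$. The corner entry of $(H_Z-E)^{-1}$ is $\pm1/\det(H_Z-E)$. So it suffices to bound this determinant from below.

The lines of $Z$ avoid the rectangle above. Together with Lemma~\ref{lem:spacing}, this shows that the $j$-th closest eigenvalue of $H_Z$ is at distance at least $cj/q$ from $E$. For fixed $\eta>0$ we obtain
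\[
\log\frac{|\det(H_Z-E-i\eta)|}{|\det(H_Z-E)|}\le\frac12\sum_{j\geq1}\log\Bigl(1+\frac{\eta^2q^2}{c^2j^2}\Bigr)\le C\eta q .
\]
The eigenvalue distribution of $H_Z$ converges to $\nu$ uniformly in the phase, since its moments are, up to $o(1)$, ergodic averages of Riemann integrable functions. By the Thouless formula and $\dist(E,\cE)\to0$,
\[
|Z|^{-1}\log|\det(H_Z-E-i\eta)|=L(E+i\eta)+o(1)\geq L_0-o(1).
\]
Taking $\eta$ small gives $|\det(H_Z-E)|\geq e^{cq}$. The left end is treated in the same way.

The second part is the argument of Fr\"ohlich, Spencer and Wittwer \cite{fsw}. Since $t$ may be arbitrarily close to $t_\zeta$, the low eigenvectors have mass $1-o(1)$ on an interval $Z'$ of length $l=o(q)$. Let $\phi,\phi'$ be two of them, with energies differing by $\epsilon$. Their Wronskian is at most $|\epsilon|$ at every site. Choose $m\in Z'$ with $|\phi(m)|^2\geq1/(2l)$, and choose $s$ so that $\psi=\phi'-s\phi$ vanishes at $m$. Then $|\psi(m+1)|\le\sqrt{2l}\,|\epsilon|$, and the difference equation gives $\|\psi\|_{\ell^2(Z')}\le C^l|\epsilon|$. By orthogonality this norm is at least $1-o(1)$.
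\end{proof}

For a phase $x$, an \emph{occurrence} of $Z_\zeta$ is an interval $m+Z_\zeta$ such that $x+m\alpha=y/q\pmod 1$ with $|y-y_\zeta|\le\rho$. For large $q$, distinct occurrences are at least $\theta q$ apart. Otherwise the limit would give two distinct points of $F$ closer than $10\theta$. Let $\Pi(x)$ be the projection onto the low eigenvectors of all occurrences, extended by zero.

\begin{proposition}\label{prop:model}
There are $\beta,c>0$ and, for large $q$, a covariant self-adjoint family $\hat K$ with $\|\hat K-K\|\le e^{-cq}$ and the following properties. The low eigenvectors of all occurrences are eigenvectors of $\hat K$, with the same eigenvalues. On the range of $1-\Pi$, the operator $\hat K$ has no spectrum in $[-\beta,\beta]$.
\end{proposition}

\begin{proof}
Let $K'$ be $K$ cut at the ends of all occurrences, and put
\[
\hat K=K'\Pi+(1-\Pi)K(1-\Pi).
\]
By Lemma~\ref{lem:endpoint}, $(K-K')\Pi$ is exponentially small, and hence so is $K-\hat K$.

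Use Lemma~\ref{lem:cuts} to cut the complement of the occurrences into pieces of length between $\theta q/4$ and $Cq$. Call the resulting operator $K''$. By Lemma~\ref{lem:local}, $K''\sim K\sim\hat K$ uniformly in $x$. Both $K''$ and $\hat K$ commute with $\Pi$. It is therefore enough to show that the eigenvalues of the new pieces stay away from zero.

If they do not, then after recentering we get a quasimode at some $(y,0)$ supported in one piece. By Lemma~\ref{lem:quasi}, the limiting segment $[t,t']\times\{y\}$ of this piece contains a point of $F$. That point is a $\Lambda$-translate of some $\zeta$. For large $q$ the piece then overlaps an occurrence of $Z_\zeta$, which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:count}
One has $r\le k'$. Suppose moreover that $\kappa\geq k$ almost everywhere in a neighborhood of $\cE$. If $U_q$ are intervals shrinking to $0$ with $|U_q|\geq e^{-o(q)}$, then
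\[
\int_{U_q}n(e)\,de\geq(k-o(1))\,|U_q| .
\]
\end{proposition}

\begin{proof}
For an interval $U$ put $\Phi(U)=q\|\mathbf 1_U(K)\dot H\mathbf 1_U(K)\|_1$, and define $\hat\Phi$ in the same way from $\hat K$. For $U\subset[-\beta,\beta]$, the operator $\mathbf 1_U(\hat K)\dot H\mathbf 1_U(\hat K)$ is a direct sum over occurrences. Its diagonal entries are the derivatives $e_{\zeta,j}'(y)$. So the area formula gives
\begin{equation}\label{eq:area}
\hat\Phi(U)\geq\sum_{\zeta,j}\int\mathbf 1_U(e_{\zeta,j}(y))\,|e'_{\zeta,j}(y)|\,dy=\int_Un .
\end{equation}
Equality holds if $|U|<\sigma_q$, because each summand then has rank at most one.

Let $U'\subset U$ be an interval at distance $s$ from the complement of $U$. The Davis--Kahan inequality \cite{daka} states that $\|\mathbf 1_{U'}(K)(1-\mathbf 1_U(\hat K))\|\le\|K-\hat K\|/s$, and likewise with $K$ and $\hat K$ exchanged. Thus
\begin{equation}\label{eq:DK}
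\Phi(U')\le\hat\Phi(U)+Cqe^{-cq}/s,\qquad \hat\Phi(U')\le\Phi(U)+Cqe^{-cq}/s .
\end{equation}

The low eigenvalues converge uniformly to $r$ lines with nonzero slopes. After decreasing $\beta$, we therefore have $n(e)\geq r$ for $o(1)\le|e|\le\beta$. For $b>\beta$, (R1), (R2) and the Cauchy--Schwarz inequality give $\Phi([-b,b])\le2bk'+o(1)$. Now \eqref{eq:area} and \eqref{eq:DK} yield $2\beta r\le2bk'$. Letting $b\to\beta$ proves $r\le k'$.

For the second claim, divide $U_q$ into equal intervals $U$ with $e^{-o(q)}\le|U|<\sigma_q$. Shrink each by $s=|U|/q$ at both ends to obtain $U'$. Lemma~\ref{lem:Q} gives $k|U'|\le\Phi(U')$. By \eqref{eq:DK} and equality in \eqref{eq:area}, $\Phi(U')\le\int_Un+o(|U|)$. It remains to sum over $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:one}]
Otherwise we can take $k'<1$ and $\cE\subset\Sigma$. Use a constant sequence $E_q\in\cE$. By Proposition~\ref{prop:count}, $r=0$, so $\Pi=0$. Proposition~\ref{prop:model} then shows that $E_q\notin\Sigma$, a contradiction.
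\end{proof}

\section{Avoided crossings}\label{sec:cross}

This section concerns real symmetric matrices only. For a matrix function $M(y)$, its \emph{count} $n(e)$ is the number of $y$ at which $e$ is an eigenvalue, with multiplicity. If $M$ jumps at $0$, we put
\[
\xi(e)=\tr\mathbf 1_{(-\infty,e)}(M(0-))-\tr\mathbf 1_{(-\infty,e)}(M(0+)).
\]
We begin with the piecewise linear case.

\begin{lemma}\label{lem:pencil}
Let $A$ be an invertible $r\times r$ matrix and $S=\sgn A$. Let $M(y)=yA+B^\pm$ for $\pm y>0$, where $B^+=B^-+|w\rangle\langle w|$. Then one of the following holds.
\begin{enumerate}
\item[(a)] On some interval $n\le r-1$. If $w=0$, then $n\le r-2$ on some interval.
\item[(b)] $S$ commutes with $B^\pm$, $Sw=-w$, and $n=r+\xi$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
The eigenvalue branches are algebraic and nonconstant. So $n$ is piecewise constant, and for all but finitely many $e$ every branch crosses the level $e$ transversally. Following the sign of $\det(M(y)-e)$ from $y=-\infty$ to $y=+\infty$, we find $n\equiv r+\xi\pmod2$ for such $e$. By interlacing, $\xi\in\{0,1\}$ and $\int\xi=\|w\|^2$. Thus if (a) fails, then $n\geq r+\xi$ almost everywhere.

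Take $Y$ so large that for $|y|\geq Y$ all eigenvalues are nonzero and their moduli increase with $|y|$. On $[-Y,Y]$ the total variation of the eigenvalues, not counting jumps, is at most $2Y\tr|A|$. For large $b$, the $2r$ branches over $|y|\geq Y$ contribute $2rb-\tr|M(Y)|-\tr|M(-Y)|$ to $\int_{-b}^bn$. Therefore
\begin{align*}
\|w\|^2\le\int_{-b}^b(n-r)&\le2Y\tr|A|-\tr|M(Y)|-\tr|M(-Y)|\\
&\le2Y\tr|A|-\tr SM(Y)+\tr SM(-Y)=-\langle w,Sw\rangle\le\|w\|^2 .
\end{align*}
All these inequalities are equalities. Hence $n=r+\xi$ almost everywhere, $Sw=-w$, and $S=\pm\sgn M(\pm Y)$. The last identity shows that $S$ commutes with $B^\pm$.
\end{proof}

In the application the couplings between eigenvalues may have very different sizes, so the lemma has to be used on several scales. The following class is stable under passing to a smaller scale.

\begin{definition}
A \emph{germ} of rank $m$ is a sequence of $C^1$ functions $M_q$ on $[-\rho_q,\rho_q]$, with values in the symmetric $m\times m$ matrices, such that $M_q(0)=o(\rho_q)$ and $M_q'$ converges uniformly to a constant invertible matrix $A$. The germ is \emph{indefinite} if $A$ is.

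A \emph{broken} germ is allowed to jump at $0$. We require $M_q(0\pm)=o(\rho_q)$ and
\begin{itemize}
\item[(B1)] $T_qM_q(0-)-M_q(0+)T_q$ has rank at most one, for some matrices with $\|T_q-1\|\to0$;
\item[(B2)] the function $\xi_q$ of $M_q$ satisfies $\max\xi_q-\min\xi_q\le1$.
\end{itemize}
\end{definition}

A jump of rank one satisfies (B1) and (B2).

\begin{lemma}\label{lem:germ}
Let $M_q$ be symmetric matrix functions of any size, defined on a fixed neighborhood of $0$. Suppose they are $C^1$ except possibly for a jump at $0$ satisfying \textup{(B1)} and \textup{(B2)}. Assume that
\begin{enumerate}
\item $M_q'$ is uniformly bounded and has oscillation $o(1)$ on each side of $0$;
\item exactly $m$ eigenvalues of each of $M_q(0\pm)$ tend to zero, the others stay away from zero, and the corresponding spectral projections $\Pi_q(0\pm)$ differ by $o(1)$;
\item the compressions of $M_q'(0\pm)$ by these projections differ by $o(1)$ and are uniformly invertible.
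\end{enumerate}
If $\rho_q\to0$ slowly enough, then along a subsequence these $m$ eigenvalues are, on $[-\rho_q,\rho_q]$, the eigenvalues of a germ. It is broken only if there is a jump, and its matrix $A$ is the limit of the compressions.
\end{lemma}

\begin{proof}
On each side of $0$ the spectral projection $\Pi_q(y)$ has a uniformly bounded derivative. Choose isometries $U(0\pm)$ from $\RM^m$ onto the ranges of $\Pi_q(0\pm)$ which differ by $o(1)$, and which agree if there is no jump. Transport them by Kato's equation $U'=\Pi_q'U$ \cite{kato}. Then $\Pi_qU'=0$, so
\[
(U^TM_qU)'=U^TM_q'U .
\]
Since $U(y)=U(0\pm)+O(\rho_q)$, this derivative converges uniformly along a subsequence. Property (B1) holds with the matrix $U(0+)^TT_qU(0-)$. Near $e=0$ the function $\xi_q$ changes only by a constant, so (B2) holds too.
\end{proof}

\begin{proposition}\label{prop:loss}
Consider finitely many germs with the same $\rho_q$, of total rank $r$. Assume that at most one is broken and at least one is indefinite. Assume also that within each germ the eigenvalues are always at least $\sigma_q>0$ apart. Let $n_q$ be the sum of the counts. Then along a subsequence there are intervals $U_q$ within $o(\rho_q)$ of $0$, with $|U_q|\geq c\sigma_q$, such that
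\[
\int_{U_q}n_q\le(r-1+o(1))\,|U_q| .
\]
If no germ is broken, $r-1$ can be replaced by $r-2$.
\end{proposition}

\begin{proof}
For fixed $r$ we use downward induction on the number of germs, which cannot exceed $r$. We carry it out first for systems with no broken germ, and then in general.

\emph{Step 1: choice of scale.} Let $s_q$ be the minimum of
\[
\max_i\|M_q^i(y_i\pm)-e\|
\]
over $e\in\RM$ and over points $y_i$, one for each germ $M^i_q$, with $y_i=0$ for the broken germ. An indefinite germ has rank at least two, so $\sigma_q/2\le s_q=o(\rho_q)$. Its matrix $A$ is not scalar, so the minimizing $e$ is $o(\rho_q)$, and then so are all the $y_i$. Put
\[
N_q(y)=\bigoplus_is_q^{-1}\bigl(M_q^i(y_i+s_qy)-e\bigr),
\]
and let $A$ now be the direct sum of the limiting derivatives. Each summand differs from its part of $yA$ by at most $1+o(1)|y|$. So bounded eigenvalues occur only for bounded $y$.

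Along a subsequence, $N_q$ converges to $N(y)=yA+B^\pm$, locally in $C^1$ on each side of $0$. By (B1), $B^+-B^-$ has rank at most one. Replacing $y$ by $-y$ if necessary, we may assume $B^+=B^-+|w\rangle\langle w|$.

For all but finitely many $y$, the matrix $A$ compresses to a scalar on each eigenspace of $N(y)$. Hence the derivatives of the ordered eigenvalues of $N_q$ converge boundedly and almost everywhere to those of $N$. By the area formula, the integral of the count over any fixed interval converges. If alternative (a) of Lemma~\ref{lem:pencil} holds for $N$, we scale that interval back by $s_q$ and are done.

\emph{Step 2: a crossing.} Assume that (b) holds. Each summand of $N$ splits into a positive part, with increasing eigenvalues, and a negative part, with decreasing eigenvalues. Only a negative part can jump, and it jumps upward. Call $e_0$ a \emph{crossing energy} if it is an eigenvalue of both parts of one summand at the same $y$, where we allow $y=0\pm$.

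A crossing energy exists. Indeed, in an indefinite summand, subtract the lowest eigenvalue of the negative part from that of the positive part. The difference runs from $-\infty$ to $+\infty$ and can only jump downward, so it vanishes somewhere.

Given $e_0$, each summand of $N-e_0$ is singular at finitely many points $y$. Its kernel there is invariant under $S$, so $A$ compresses to an invertible matrix on it. Away from the jump, Lemma~\ref{lem:germ} produces an unbroken germ from $N_q-e_0$ at each such point. These germs have a common radius $\rho_q'\to0$ and eigenvalue separation $\sigma_q/s_q$. A germ produced at a crossing is indefinite. If $\rho_q'\to0$ slowly, eigenvalues of $N_q$ within $o(\rho_q')$ of $e_0$ occur only within $\rho_q'$ of the singular points.

On the cyclic subspace of $w$, the eigenvalues $\lambda_i^\pm$ of $B^\pm$ interlace strictly, and $\supp\xi=\bigcup_i[\lambda_i^-,\lambda_i^+]$. On its orthogonal complement $B^+=B^-$. There are two cases.

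\emph{Step 3: some crossing energy $e_0$ lies outside $\supp\xi$.} This always happens if no germ is broken. Now $B^+-e_0$ and $B^--e_0$ have the same kernel, so Lemma~\ref{lem:germ} also applies at the jump. We get a new system of germs. Its total rank is $r$, since the count of $N$ equals $r$ near $e_0$.

If the old system had a broken germ and the new one has none, we use the unbroken case. Otherwise the new system has more germs than the old one. For if not, every summand of $N$ would equal $e_0$ at one point, and the broken summand would do so at $0\pm$. That contradicts the minimality of $s_q$. So the induction hypothesis applies, and we scale back by $s_q$.

\emph{Step 4: all crossing energies lie in $\supp\xi$.} Then $w\ne0$. Let $\mathcal P$ be the spectrum at $y=0$ of the positive part of the broken summand. We claim that some crossing energy $e_0$ lies outside $\mathcal P$.

If one crossing energy belongs to $\mathcal P$, then $\mathcal P$ meets a component $[\lambda^-,\lambda^+]$ of $\supp\xi$. Suppose first that $\mathcal P$ meets $[\lambda^-,\lambda^+)$, and let $\lambda$ be its largest point there. The increasing branch starting at $\lambda$ meets the decreasing branch starting at $\lambda^+$ at some $y>0$. The energy of this crossing is in $(\lambda,\lambda^+)$, so it is outside $\mathcal P$. In the remaining case $\mathcal P\cap[\lambda^-,\lambda^+]=\{\lambda^+\}$. The increasing branch through $\lambda^+$ then meets the decreasing branch ending at $\lambda^-$ at some $y<0$, at an energy in $(\lambda^-,\lambda^+)$. This proves the claim.

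At this $e_0$ the crossing gives an unbroken germ. Let $r'$ be the total rank of all the unbroken germs from Step 2. Within $\rho_q'$ of the jump, the eigenvalues of the broken summand of $N_q$ close to $e_0$ are all strictly decreasing, because $e_0\notin\mathcal P$. Their contribution to the count at $e$ is at most the number of them below $e$ at $0-$, plus the number not below $e$ at $0+$. This sum equals $m+\xi_q(e)$, where the integer $m$ depends only on $B^\pm$ and $e_0$.

For $N$ itself the same formula is exact for almost every $e$ near $e_0$, and the total count is $r+\xi$. Hence $r'+m=r$. For large $q$ the function $\xi_q$ takes both values $0$ and $1$, so $\xi_q\le1$ by (B2). By the unbroken case, there are intervals on which the unbroken germs have average count at most $r'-2+o(1)$. On these intervals the total average is at most
\[
r'-2+m+1+o(1)=r-1+o(1).\qedhere
\]
\end{proof}

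\section{Gaps}\label{sec:gaps}

In this section $J\subset\Sigma$ is an open interval and $\cE\subset J$. We have to find a regular sequence for which one of the boxes $Z_\zeta$ is indefinite. We first show that both slopes occur.

\begin{lemma}\label{lem:signs}
Every regular sequence has lines of positive and of negative slope.
\end{lemma}

\begin{proof}
Let $0\le\Xi\le1$ be the spectral shift function of the pair $H(0)$, $H(0-)$. Thus (see \cite[Chapter~11]{simon})
\[
1+dG_{00}(0,z)=\exp\int\frac{\Xi(E)}{E-z}\,dE,\qquad \tr\bigl(\varphi(H(0-))-\varphi(H(0))\bigr)=\int\varphi'\,\Xi
\]
for polynomials $\varphi$. The periodic function $\langle\delta_0,\varphi(H(x))\delta_0\rangle$ is piecewise $C^1$. Its derivative integrates to $\tau(\varphi'(H)\dot H)$, and its jumps add up to $-\int\varphi'\,\Xi$. Consequently
\[
\tau(QP_I)=\tau(\dot HP_I)=\int_I\Xi\qquad\text{for all intervals }I .
\]

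We claim that $P_I\dot HP_I$ is not semidefinite for any open interval $I\subset J$. If it is nonpositive, then so is $QP_I$. Then $\kappa=-\Xi\le0$ almost everywhere on $I$, contrary to Theorem~\ref{th:one}. If it is nonnegative, then $\kappa=\Xi$, so $\Xi=1$ almost everywhere on $I$. In that case $G_{00}(0,z)$ continues analytically through $I$ with real values. Now
\[
-1/G_{00}(0,z)=z-f(0)+m_+(z)+m_-(z),
\]
where $m_\pm$ are the Borel transforms of the spectral measures of $\delta_{\pm1}$ for the two half-line operators. So these measures are discrete in $I$. The vectors $\delta_{\pm1}$ are cyclic, hence $I$ contains no essential spectrum of $H(0)$. This contradicts $I\subset\Sigma$ and proves the claim.

Apply the claim to $I=(E_q-q^{-2},E_q+q^{-2})$. There are a phase $x$ and a unit vector $u$ in the range of $P_I(x)$ with $\langle u,\dot H(x)u\rangle<0$. Cut $\ZM$ negligibly into pieces of length between $q$ and $3q$. Up to $o(1)$, the vector $u$ lies in the spectral subspace of the cut operator for an interval shrinking to $0$. This subspace and $\dot H$ both split over the pieces. So one piece carries a unit vector $v$ of that subspace with $\langle v,\dot Hv\rangle\le o(1)$. After recentering, Lemma~\ref{lem:quasi} gives a line with $a_j\le0$, and hence $a_j<0$. The other sign is obtained in the same way.
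\end{proof}

The next proposition is the only place where the arithmetic of $\alpha$ requires a distinction of cases.

\begin{proposition}\label{prop:resonance}
There is a regular sequence for which two lines with slopes of opposite sign have the same location and pass through the same point $(y,0)$.
\end{proposition}

\begin{proof}
It suffices to find, for each $\epsilon>0$, a regular sequence with $E_q\in\cE$ and two lines of opposite slope located within $4\epsilon$ of each other. Indeed, these lines meet at some $(y,e)$. Replace $E_q$ by $E_q+e/q$, which is still regular. We then have two quasimodes at $(y,0)$ with slopes of opposite sign, supported in an interval of length $5\epsilon q$. Let $\epsilon\to0$, take one sufficiently large $q$ for each $\epsilon$, and recenter. For the resulting regular sequence, Lemma~\ref{lem:quasi} gives two lines through one point $(y,0)$ and with one location, with slopes $\geq0$ and $\le0$. Both slopes are nonzero by Proposition~\ref{prop:lines}.

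Start with a constant sequence $E_q=E_0$, where $E_0$ is a density point of $\cE$. By Lemma~\ref{lem:signs} there are lines $\ell_\pm$ with slopes $a_+>0>a_-$.

\emph{Bounded partial quotients.} Here $|m|\dist(m\alpha,\ZM)\geq c$ for $m\ne0$, so every nonzero $(t,y)\in\Lambda$ has $|ty|\geq c$. The projection of $\Lambda$ to the $t$-axis is thus injective, and its image is dense. By Lemma~\ref{lem:quasi}, some translate of $\ell_-$ is a line located within $\epsilon$ of $\ell_+$.

\emph{Unbounded partial quotients.} We choose the denominators so that $q^+/q\to\infty$, and find the required lines on the scale $q^+$. Put $h=q\alpha-p$, where $p/q$ is the convergent. Then $q^+|h|\to1$, and translation by $q$ sites changes the phase by $h$.

Take $t\in\mathcal T$ and an integer $D$ such that both $\ell_\pm$ are located in $(t,t+D)$. The cut at $c(t)$ and its translate by $Dq$ bound a box $Z_0$, and $\ell_\pm$ are among its lines. Choose $e_1$ close to the energy at which $\ell_\pm$ meet, and define $y_\pm$ by $\ell_\pm(y_\pm)=e_1$. We can arrange that $|y_+-y_-|<\epsilon$, and that for some $0<\rho_1<\epsilon$ the following holds for each sign. The rectangle
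\[
|y-y_\pm|\le2\rho_1,\qquad|e-e_1|\le3\rho_1\|f'\|_\infty
\]
meets no line of $Z_0$ other than copies of $\ell_\pm$, and no site of $Z_0$ meets the discontinuity for these $y$.

Let $Z$ be the union of the translates $Z_0+jDq$ for which $s_j=jDqh$ satisfies $|s_j|\le\rho_1$. Its length is $(2\rho_1+o(1))q^+$. Cutting at the ends of $Z$, and then between the translates, Lemma~\ref{lem:local} gives
\[
K_Z[y]\sim\bigoplus_jK_{Z_0}[y+s_j]
\]
uniformly for $|y-y_+|\le\rho_1$. Let $\psi$ be a normalized eigenvector of $K_Z[y]$ whose eigenvalue $e$ is within $2\rho_1\|f'\|_\infty$ of $e_1$. By Proposition~\ref{prop:lines}, $\langle\psi,\dot H\psi\rangle=a_++o(1)$. Moreover, $\psi$ has mass $1-o(1)$ on the translates with $\ell_+(y+s_j)=e+o(1)$.

At $y=y_+$ there is an eigenvalue $e_1+o(1)$. It is simple and continues as a $C^1$ function of $y$ with derivative $a_++o(1)$. It therefore equals $\ell_+(y)+o(1)$ for $|y-y_+|\le\rho_1$. Its eigenvector stays concentrated where $s_j=o(1)$, that is, within $o(q^+)$ of the origin.

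Since $E_0$ is a density point, there are $E_q'\in\cE$ with $q(E_q'-E_0)\to e_1$. The corresponding eigenvalue of $H_Z$ equals $E_q'$ exactly at some phase $x_+=(y_++o(1))/q$. Multiply its eigenvector by a cutoff with Lipschitz constant $O(1/q^+)$ which is $1$ on the middle third of $Z$ and vanishes near the ends. Do the same for $\ell_-$. This gives unit vectors $u_\pm$ supported in $[-\epsilon q^+,\epsilon q^+]$ with
\[
\|(H(x_\pm)-E_q')u_\pm\|=o(1/q^+),\qquad\langle u_\pm,\dot H(x_\pm)u_\pm\rangle\to a_\pm .
\]

Finally choose $m$ with $|x_-+mh-x_+|\le|h|$, and translate $u_-$ by $mq$ sites. Note that $|mq|\le(\epsilon+o(1))q^+$. The two phases now differ by $O(1/q^+)$. After recentering, both vectors are quasimodes for the regular sequence $(q^+,E_q')$. Lemma~\ref{lem:quasi} gives lines of opposite slope located within $4\epsilon$ of each other.
\end{proof}

\subsection{Proof of Theorem~\ref{th:step}}
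Suppose that $\kappa\geq k$ almost everywhere on $J$, but that $\kappa\le k'<k+1$ on a subset of positive measure. Choose $\cE$ inside this subset, and take the regular sequence of Proposition~\ref{prop:resonance}.

Apply Lemma~\ref{lem:germ} to each matrix function $K_{Z_\zeta}[y_\zeta+\cdot\,]$. Its hypotheses hold by the uniform continuity of $f'$, Lemma~\ref{lem:linear} and Proposition~\ref{prop:lines}. We obtain germs of total rank $r$. Only the germ of $\zeta=(0,0)$ can be broken, and one germ is indefinite by the choice of the sequence. If $\rho_q\to0$ slowly, their total count equals $n(e)$ for $|e|=o(\rho_q)$. By Lemma~\ref{lem:endpoint}, their eigenvalues are separated by $\sigma_q=e^{-o(q)}$.

Proposition~\ref{prop:loss} provides intervals of length at least $e^{-o(q)}$ on which the average of $n$ is at most $r-1+o(1)$. Proposition~\ref{prop:count} then gives
\[
k\le r-1\le k'-1<k,
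\]
a contradiction.\qed

\section{Intervals for Lipschitz potentials}\label{sec:lip}

We prove Theorem~\ref{th:lip} by successive periodic approximation, in the manner of \cite{ak,adz}. For $\alpha=p/q$, a continuous function $f$ on $[0,1]$ is encoded by the curve of $q$-periodic potentials
\[
\Gamma_n(x)=f(\{x+np/q\}),\qquad 0<x<1/q .
\]
Any Lipschitz curve with the same limits at its two ends comes from a function on $[0,1]$ with the same values at the points $j/q$. That function has the Lipschitz constant of the curve, measured in the supremum norm.

\begin{definition}
An energy $E$ is \emph{swept} by $(p/q,f)$ if there are $x_1<x_2$ in $(0,1/q)$ such that $E$ is in the resolvent set of both $H(x_1)$ and $H(x_2)$, and these operators have different numbers $j_1\ne j_2$ of bands below $E$.
\end{definition}

The swept set is open. By continuity, each swept energy belongs to $\sigma(H(x))$ for some $x\in(x_1,x_2)$.

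\begin{lemma}\label{lem:swept}
Let $J'$ be a compact interval swept by $(p/q,f)$. Let $H'$ be the operator with the same $f$ and frequency $p'/q'=p/q+h$, where $h=1/(qq')$. There is $c>0$ such that for large $q'$, with $\gamma=e^{-cq'}$:
\begin{enumerate}
\item[(a)] $|\sigma(H'(x))\cap J'|\le\gamma$ for every $x$;
\item[(b)] every $E\in J'$ is within $\gamma$ of $\bigcup_x\sigma(H'(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness we may use the same $x_1,x_2$ for all $E$. Then $E$ is at distance at least some $2\eta$ from both spectra $\sigma(H(x_i))$. Call an interval of sites a \emph{barrier} if the potential on it is within $\eta$ of a translate of $\Gamma(x_1)$ or $\Gamma(x_2)$. By the Combes--Thomas estimate, a bounded solution at energy $E$ decays exponentially from the ends of a barrier into its interior.

(a) Every orbit of $p'/q'$ passes within $1/q'$ of $x_1$. So every period of $H'(x)$ contains a barrier of length $cq'$. A Floquet solution $\psi$ with energy in $J'$, normalized on one period, is exponentially small in the middle of this barrier. The derivative of its eigenvalue in the Floquet angle is at most $2|\psi_n\psi_{n+1}|$, for every $n$. Summing over the $q'$ bands gives (a).

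(b) Let $\pi$ be the nearest-point retraction of $\RM$ onto $[x_1,x_2]$. For $x\in\RM$, let $\tilde H(x)$ have the potential $\Gamma_n(\pi(x+nh))$. This operator agrees with $H'(x)$ where $x_1\le x+nh\le x_2$, and $E$ lies outside its essential spectrum.

Suppose that $E$ is not an eigenvalue for any $x$, and put $P(x)=\mathbf 1_{(-\infty,E)}(\tilde H(x))$. The difference $P(x)-P(0)$ is continuous in trace norm and has integer trace. Its trace is therefore zero. On the other hand, $\tilde H(qh)$ is the translate of $\tilde H(0)$ by $q$ sites. So the sum of the diagonal entries of $P(qh)-P(0)$ telescopes to $j_2-j_1\neq0$.

Hence $E$ is an eigenvalue of some $\tilde H(x)$. For small fixed $\eta'$, the half-lines $x+nh\le x_1+\eta'$ and $x+nh\geq x_2-\eta'$ are barriers. The restriction of the eigenfunction to $x_1\le x+nh\le x_2$ is thus a trial vector for $H'(x)$ with exponentially small error.
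\end{proof}

\begin{proposition}\label{prop:close}
Let $f$ be Lipschitz, and let $J$ be a compact interval swept by $(p/q,f)$. For $p'/q'$ as above with $q'\to\infty$, there are functions $\tilde f$ with the same values as $f$ at $0$ and $1$, such that $J$ is swept by $(p'/q',\tilde f)$ and
\[
\|\tilde f-f\|_\infty\to0,\qquad\Lip\tilde f\le(1+o(1))\Lip f .
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:swept} to a slightly larger interval $J'$. For $1\le j\le q'$, let $B_j$ be the closure of the union of the $j$-th bands of $H'(x)$ over $0<x<1/q'$. Choose phases $x_j^\pm$ at which this band comes within $\gamma$ of the top and of the bottom of $B_j$.

Suppose that $E\in B_j$ is farther than $\gamma$ from the ends of $B_j$ and lies in neither spectrum $\sigma(H'(x_j^\pm))$. Then the $j$-th band is above $E$ at $x_j^+$ and below $E$ at $x_j^-$, so $E$ is swept by $(p'/q',f)$. By Lemma~\ref{lem:swept}, the rest of $J$ is covered by $O(q'^2)$ subintervals of length at most $2\gamma$.

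For each of these subintervals, choose a potential $v$ on the curve of $(p'/q',f)$ whose spectrum comes within $4\gamma$ of all its points. Insert into the curve, at $v$, the loop
\[
v+s\mathbf 1,\qquad s:\ 0\to6\gamma\to-6\gamma\to0,
\]
traversed at speed $\Lip f$. Along the loop the spectrum moves rigidly. Let $E$ be in the subinterval. By Lemma~\ref{lem:swept}(a), there are $s_1\in(4\gamma,6\gamma)$ and $s_2\in(-6\gamma,-4\gamma)$ such that $E-s_1$ and $E-s_2$ lie outside the spectrum of $v$. There is spectrum between these two points, so $E$ is now swept.

The loops have total duration $O(q'^2\gamma)=o(1/q')$. Reparametrize the enlarged curve linearly by $(0,1/q')$, and let $\tilde f$ be the corresponding function. Energies that were already swept remain so, and both estimates follow.
\end{proof}

\subsection{Proof of Theorem~\ref{th:lip}}
For $\alpha_0=0/1$ one has $\sigma(H(x))=f_0(x)+[-2,2]$, so $J$ is swept by $(\alpha_0,f_0)$. Proposition~\ref{prop:close} gives pairs $(\alpha_m,f_m)$ which sweep $J$, with $\alpha_m$ rational and strictly increasing. Each step can be made as small as we wish. We can thus arrange that the limit $(\alpha,f)$ satisfies the stated bounds and has Liouville $\alpha$. We can also keep it in any neighborhood of $(\alpha_m,f_m)$ in $\RM\times C([0,1])$ that is prescribed at step $m$. We prescribe two conditions.

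First, every $E\in J$ is in the spectrum at step $m$ for a phase whose orbit avoids $0$. By compactness, finitely many finitely supported trial vectors show that every point of $J$ is within $1/m$ of $\bigcup_x\sigma(H(x))$. They show the same for all nearby pairs. Hence $J\subset\Sigma$ in the limit.

Second, let $\mu_x$ be the sum of the spectral measures of $\delta_0$ and $\delta_1$. By Kotani's theorem \cite{df}, for irrational $\alpha$, almost every $x$ and almost every $E$ with $L(E)=0$, the two Weyl solutions at $E+i0$ are complex conjugate up to a factor. This implies $\im G_{00}+\im G_{11}\geq1$ there. So for every interval $I$ and almost every $x$,
\begin{equation}\label{eq:kotani}
|\{L=0\}\cap I|\le\pi\mu_x(I).
\end{equation}
At step $m$, cover $J$ by finitely many closed intervals $I$, each of which misses the spectrum for some phase whose orbit avoids $0$. At that phase $\mu_x(I)=0$. The quantity $\mu_x(I)$ is upper semicontinuous under pointwise convergence of bounded potentials. It is therefore as small as we wish for all nearby pairs and nearby phases. By \eqref{eq:kotani} we can require $|\{L=0\}\cap J|\le1/m$ for the limit. Hence $L>0$ almost everywhere on $J$.\qed

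\begin{thebibliography}{99}

\bibitem{ak} D.~V.~Anosov and A.~B.~Katok, {\it New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{asch} J.~Asch and A.~Knauf, {\it Motion in periodic potentials}, Nonlinearity \textbf{11} (1998), 175--200.

\bibitem{adz} A.~Avila, D.~Damanik, and Z.~Zhang, {\it Singular density of states measure for subshift and quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. \textbf{330} (2014), 469--498.

\bibitem{aj} A.~Avila and S.~Jitomirskaya, {\it The Ten Martini Problem}, Ann. of Math. (2) \textbf{170} (2009), 303--342.

\bibitem{df} D.~Damanik and J.~Fillman, {\it One-Dimensional Ergodic Schr\"odinger Operators: I. General Theory}, Graduate Studies in Mathematics 221, Amer. Math. Soc., 2022.

\bibitem{dk} D.~Damanik and R.~Killip, {\it Ergodic potentials with a discontinuous sampling function are non-deterministic}, Math. Res. Lett. \textbf{12} (2005), 187--192.

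\bibitem{dl} D.~Damanik and D.~Lenz, {\it Zero-measure Cantor spectrum for Schr\"odinger operators with low-complexity potentials}, J. Math. Pures Appl. \textbf{85} (2006), 671--686.

\bibitem{daka} C.~Davis and W.~M.~Kahan, {\it The rotation of eigenvectors by a perturbation. III}, SIAM J. Numer. Anal. \textbf{7} (1970), 1--46.

\bibitem{fv} Y.~Forman and T.~VandenBoom, {\it Localization and Cantor spectrum for quasiperiodic discrete Schr\"odinger operators with asymmetric, smooth, cosine-like sampling functions}, arXiv:2107.05461.

\bibitem{fsw} J.~Fr\"ohlich, T.~Spencer, and P.~Wittwer, {\it Localization for a class of one dimensional quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. \textbf{132} (1990), 5--25.

\bibitem{gjy} L.~Ge, S.~Jitomirskaya, and J.~You, {\it The Supercritical Ten Martini Problem}, preprint, arXiv:2611.13068 (2026).

\bibitem{gs} M.~Goldstein and W.~Schlag, {\it On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations}, Ann. of Math. (2) \textbf{173} (2011), 337--475.

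\bibitem{hsy} R.~Han, W.~Schlag, and F.~Yang, {\it Cantor spectrum at a fixed Diophantine frequency}, preprint, arXiv:2611.31904 (2026).

\bibitem{jk} S.~Jitomirskaya and I.~Kachkovskiy, {\it Sharp arithmetic localization for quasiperiodic operators with monotone potentials}, preprint, arXiv:2407.00703 (2024).

\bibitem{jls} S.~Jitomirskaya, N.~Levi, and T.~Stoiber, {\it (Sharp arithmetic) localization beyond transversality}, preprint, arXiv:2610.17139 (2026).

\bibitem{js} S.~Jitomirskaya and T.~Stoiber, {\it Large gaps and the ten martini problem for monotone quasiperiodic Schr\"odinger operators}, preprint, arXiv:2611.21544 (2026).

\bibitem{kps} I.~Kachkovskiy, L.~Parnovski, and R.~Shterenberg, {\it On gaps in the spectra of quasiperiodic Schr\"odinger operators with discontinuous monotone potentials}, Int. Math. Res. Not. \textbf{2025}, no.~7, rnaf085.

\bibitem{kato} T.~Kato, {\it Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

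\bibitem{ls} Y.~Last and B.~Simon, {\it Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Invent. Math. \textbf{135} (1999), 329--367.

\bibitem{simon} B.~Simon, {\it Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{sinai} Ya.~G.~Sinai, {\it Anderson localization for one-dimensional difference Schr\"odinger operator with quasiperiodic potential}, J. Stat. Phys. \textbf{46} (1987), 861--909.

\bibitem{wz} Y.~Wang and Z.~Zhang, {\it Cantor spectrum for a class of $C^2$ quasiperiodic Schr\"odinger operators}, Int. Math. Res. Not. \textbf{2017}, no.~8, 2300--2336.

\end{thebibliography}
\end{document}
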